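\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[letterpaper]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\bbT}{\mathbb T}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\avg}[1]{\langle #1\rangle}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\trel}{t_{\mathrm{rel}}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diam}{diam}
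\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\artanh}{artanh}

\begin{document}

\title{Polynomial mixing for the critical Ising model in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Glauber dynamics for the Ising model on $\Z^d$ is expected to mix in polynomial time at the critical temperature. This was proved by Lubetzky and Sly for $d=2$ and by Bauerschmidt and Dagallier for $d\ge5$.

We prove it for $d=3$, on boxes and tori, uniformly over boundary conditions and external fields. We deduce that the infinite-volume relaxation time is at most a power of $(\beta_c-\beta)^{-1}$, and that at $\beta_c$ the magnetization decays as a power of time. The main step is an equilibrium estimate: in the critical FK--Ising model on $\Z^3$, an annulus with radii $r$ and $R$ is crossed with probability $O((r/R)^c)$, even when both of its boundary components are wired. The proof uses the Ding--Song--Sun inequality and recent bounds on the critical bubble diagram and one-arm probability.
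\end{abstract}

\maketitle

\section{Introduction}

The \emph{ferromagnetic Ising model} on a finite graph $(V,E)$, with couplings $J\in[0,\infty)^E$ and external field $h\in\R^V$, is the probability distribution
\begin{equation}\label{eq:gibbs}
\mu^h(\sigma)=\frac1Z\exp\Big(\sum_{uv\in E}J_{uv}\sigma_u\sigma_v+\sum_{v\in V}h_v\sigma_v\Big),\qquad \sigma\in\{-1,+1\}^V .
\end{equation}
When all couplings on the lattice $\Z^d$, $d\ge2$, equal $\beta$ and there is no field, the model has a phase transition at a critical value $\beta_c=\beta_c(d)$. Correlations decay exponentially for $\beta<\beta_c$, and there is long-range order for $\beta>\beta_c$.

This paper concerns $d=3$. We write $\Lambda_n=[-n,n]^3\cap\Z^3$, and $\bbT_n=(\Z/n\Z)^3$ for $n\ge3$. Our estimates are uniform over the following class.

\begin{definition}
An Ising model is \emph{$\beta$-admissible} if $V$ is a finite subset of $\Z^3$ or a subset of a torus $\bbT_n$, the edges join nearest neighbors, and all couplings lie in $[0,\beta]$. The field is arbitrary.
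\end{definition}

A spin boundary condition acts as a field on the adjacent vertices. The class therefore contains all boundary conditions, and it is closed under conditioning on some of the spins.

The \emph{Glauber dynamics} for \eqref{eq:gibbs} is the continuous-time Markov chain $(X_t)$ in which
\begin{enumerate}
\item each vertex carries an independent rate-one Poisson clock;
\item when the clock at $v$ rings, the spin at $v$ is resampled from its conditional law given all the other spins.
\end{enumerate}
Its \emph{mixing time} $\tmix$ is the time needed to come within total variation distance $1/4$ of $\mu^h$ from the worst initial state. Its \emph{relaxation time} $\trel$ is the inverse of the spectral gap.

Away from $\beta_c$ the order of these quantities on a torus of side $n$ is known. The mixing time is logarithmic in $n$ for $\beta<\beta_c$ \cite{MO}, and exponential in $n^{d-1}$ for $\beta>\beta_c$ \cite{Pisztora,Bodineau}. At $\beta_c$, the theory of critical slowing down predicts a power of $n$ \cite{HH}. We prove a polynomial upper bound in three dimensions. The next three subsections describe this result, its consequences in infinite volume, and the equilibrium estimate behind it.

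\subsection{Mixing at the critical point}

Our main result is the following.

\begin{theorem}\label{thm:main}
There are constants $C,z<\infty$ such that, for every $n\geq 1$ and every $\beta_c$-admissible model with $V\subseteq\Lambda_n$ or $V\subseteq\bbT_n$,
\[
\trel\le Cn^z\qquad\text{and}\qquad \tmix\le Cn^z .
\]
In particular, the critical three-dimensional Ising model mixes in polynomial time under free, periodic, plus, minus and all mixed boundary conditions.
\end{theorem}

Lubetzky and Sly \cite{LS} proved the corresponding statement on $\Z^2$. They used the crossing estimates of Duminil-Copin, Hongler and Nolin \cite{DHN}, whose proof is specific to the plane. Bauerschmidt and Dagallier \cite{BD} proved it for $d\ge5$, by a general bound that is exponential in the integral of the susceptibility over $\beta$. That bound is polynomial when the susceptibility is $O((\beta_c-\beta)^{-1})$, but in three dimensions the susceptibility is expected to diverge with a larger exponent. The remaining cases $d=3,4$ are stated as open in, for example, \cite{PS}. To our knowledge, the published upper bounds for $d=3$ are all exponential in a power of $n$.

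\begin{remark}
A power of $n$ is necessary in zero field, as one sees by testing the Dirichlet form on the total magnetization. Our exponent $z$ is not explicit, and we make no attempt to reach the predicted value, which is slightly above $2$.
\end{remark}

\subsection{Critical slowing down in infinite volume}

The dynamical critical exponent can also be defined through the divergence of the relaxation time as $\beta\uparrow\beta_c$, or through the decay of the magnetization at $\beta_c$. Theorem~\ref{thm:main} implies that it is finite in both senses.

\begin{theorem}\label{thm:slowing}
There are constants $C,z'<\infty$ and $c>0$ for which the following hold.
\begin{enumerate}[(i)]
\item For every $0<\beta<\beta_c$ and every $\beta$-admissible model,
\[
\trel\le C(\beta_c-\beta)^{-z'}\qquad\text{and}\qquad \tmix\le C(\beta_c-\beta)^{-z'}\log(2|V|).
\]
The zero-field dynamics on $\Z^3$ has spectral gap at least $c(\beta_c-\beta)^{z'}$.
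\item The zero-field dynamics on $\Z^3$ at $\beta_c$, started from all plus, satisfies
\[
0\le \bbE[X_t^+(0)]\le Ct^{-c}\qquad\text{for all }t\ge1 .
\]
\end{enumerate}
\end{theorem}

Positivity of the gap for each fixed $\beta<\beta_c$ is classical \cite{MO}; the point of (i) is the polynomial dependence on $\beta_c-\beta$, previously known for $d\ge5$ \cite{BD}. In connection with (ii), Hu \cite{Hu} derived power-law decay of the critical autocorrelation from hypotheses that include a polynomial log-Sobolev bound in finite volume.

\subsection{Crossing probabilities and spatial mixing}

For integers $0\le r\le R$, let $\mathbb A(r,R)$ be the graph obtained from $\Z^3$ by contracting $\Lambda_r$ to one vertex and $\Z^3\setminus\Lambda_R$ to another. Let $q(r,R)$ be the probability that these two vertices are connected in the critical FK--Ising model on $\mathbb A(r,R)$. By the Edwards--Sokal coupling, $q(r,R)$ is also the correlation of the two corresponding spins in zero field at $\beta_c$.

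\begin{theorem}\label{thm:crossing}
There is $c>0$ such that $q(r,R)\le 3(r/R)^c$ for all $1\le r\le R$.
\end{theorem}

Wiring the two boundary components to each other changes the crossing probability from $q$ to $2q/(1+q)$. Hence the bound holds, up to a factor of two, for every FK boundary condition on the annulus. A covering argument and the FKG inequality then show that, in infinite volume, boxes of any fixed shape are crossed with probability bounded away from one. For Bernoulli percolation this is the hypothesis from which Borgs, Chayes, Kesten and Spencer \cite{BCKS} derived hyperscaling.

The dynamics enters only through the following consequence. Distances are measured in the maximum norm.

\begin{corollary}\label{cor:ratio}
For every $\alpha>0$ there is $K_\alpha<\infty$ with the following property. Let $\mu^h$ be $\beta_c$-admissible, and let $A,B\subseteq V$ be disjoint sets with $\dist(A,B)\ge\alpha\diam(A)$. Then, for all configurations $a$ on $A$ and $b$ on $B$,
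\[
K_\alpha^{-1}\le\frac{\mu^h(\sigma_A=a,\ \sigma_B=b)}{\mu^h(\sigma_A=a)\,\mu^h(\sigma_B=b)}\le K_\alpha .
\]
\end{corollary}

The closest earlier result is due to Li, Mei and Xia \cite{LMX}. Building on a bubble bound of Huang \cite{Huang} (see also Chang, Liu, Ma and Xu \cite{CLMX}), they determined the critical one-arm probability up to constants. They also showed that a plus boundary condition on $\Lambda_{4r}$ increases the probability of any event in $\Lambda_r$ by at most a constant factor. Their method is to cancel the magnetization on a separating layer, and then to change the couplings while keeping the spin means fixed; compensating fields also appear in \cite{CLMX}. We use this method in Section~\ref{sec:decoupling}.

An upper bound with an unspecified constant does not suffice for our purposes. Two rigidly locked spins satisfy it with constant $2$, yet they form a perfect bottleneck. What the dynamics needs is the \emph{lower} bound in Corollary~\ref{cor:ratio}, in an arbitrary field. We obtain it in three steps.
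\begin{enumerate}
\item We prove a form of the cancellation inequality whose constant tends to $1$ when the magnetization on the layer is small compared with the critical fluctuations there.
\item We show that such a layer exists between two wired boundaries once $R/r$ is large. A ball of plus spins cannot cause a bias of the order of the fluctuations at many scales at once, because different scales are nearly uncorrelated. This brings the constant below $2$ and gives Theorem~\ref{thm:crossing}.
\item We transfer the estimate to arbitrary fields by applying the Ding--Song--Sun inequality \cite{DSS} to a contracted graph.
\end{enumerate}
Theorem~\ref{thm:main} then follows from a recursion over boxes that loses a constant factor per scale, as in \cite{LS}.

\begin{remark}
The three-dimensional input is Theorem~\ref{thm:input}, which we quote from the recent preprints \cite{Huang,LMX}. Its analog is expected to fail by logarithmic factors when $d=4$, and we do not settle that case.
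\end{remark}

\section{Preliminaries and notation}\label{sec:prelim}

Here we fix notation and state the results that we use without proof. General references are \cite{FV,Grimmett} for the equilibrium theory and \cite{LP} for Markov chains.

\subsection{Correlation inequalities}

Expectation under $\mu^h$ is written $\avg{\cdot}^h$, and we omit the superscript when $h=0$. A subscript $J$ indicates the couplings when they vary. We write $\{A=+\}$ for the event that all spins in $A$ are $+1$, and similarly $\{A=-\}$. Set
\[
\Phi_J(k)=\log\avg{e^{k\cdot\sigma}}_J,\qquad k\in\R^V .
\]

\emph{Griffiths' inequalities} state that, for $h\ge0$, the expectation of any product of spins is nonnegative and nondecreasing in $J$ and $h$, and that any two such products are nonnegatively correlated. In particular, $\Phi_J(k)$ is nondecreasing in $J$ and $k$ when $k\ge0$. Also, contracting a set of vertices can only increase zero-field correlations.

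For every $h$, the measure $\mu^h$ and all its marginals satisfy the \emph{FKG lattice condition}. In particular, spin means are nondecreasing in the field and in the boundary condition.

We make repeated use of the following inequality, which allows fields of mixed sign.

\begin{theorem}[{Ding, Song and Sun \cite{DSS}}]\label{thm:DSS}
For a ferromagnetic Ising model on any finite graph, all $k\in\R^V$ and $p\in[0,\infty)^V$, and all $x,y\in V$,
\begin{gather}
\avg{\sigma_x}^{k+p}-\avg{\sigma_x}^{k-p}\le2\avg{\sigma_x}^p,\label{eq:DSS1}\\
\avg{\sigma_x\sigma_y}^k-\avg{\sigma_x}^k\avg{\sigma_y}^k\le\avg{\sigma_x\sigma_y}.\label{eq:DSS2}
\end{gather}
\end{theorem}

We record two consequences. By \eqref{eq:DSS2} and Taylor's formula,
\begin{equation}\label{eq:taylor}
\Phi_J(k+h)\le\Phi_J(k)+h\cdot\avg{\sigma}^k+\tfrac12\avg{(h\cdot\sigma)^2}\qquad(k\in\R^V,\ h\ge0).
\end{equation}
Next, for $a,b\ge0$, add the instances $(k,p)=(a,b)$ and $(k,p)=(b,a)$ of \eqref{eq:DSS1}. By spin-flip symmetry this gives $\avg{\sigma_x}^{a+b}\le\avg{\sigma_x}^a+\avg{\sigma_x}^b$. Sending the fields to infinity on sets $A$ and $B$, we obtain
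\begin{equation}\label{eq:subadd}
\avg{\sigma_x\mid A\cup B=+}\le\avg{\sigma_x\mid A=+}+\avg{\sigma_x\mid B=+}.
\end{equation}

\subsection{The critical model on \texorpdfstring{$\Z^3$}{Z3}}

Let $|x|$ be the maximum norm, and put $\Lambda_r(x)=x+\Lambda_r$ and $\partial\Lambda_r=\Lambda_{r+1}\setminus\Lambda_r$. Let $\mu_c$ be the limit of the zero-field models on $\Lambda_n$ with free boundary and all couplings equal to $\beta_c$. It is a translation-invariant and flip-symmetric Gibbs measure. Define
\[
G(x)=\mu_c(\sigma_0\sigma_x),\qquad g(r)=G(re_1),\qquad\chi_r=\sum_{x\in\Lambda_r}G(x).
\]
Let $\pi_\beta(r)$ be the mean of $\sigma_0$ in $\Lambda_r$ with couplings $\beta$, no field, and plus spins outside $\Lambda_r$. We abbreviate $\pi=\pi_{\beta_c}$.

The Messager--Miracle-Sol\'e inequalities \cite{MMS} say that $g$ is nonincreasing and
\begin{equation}\label{eq:MMS}
g(\|x\|_1)\le G(x)\le g(|x|).
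\end{equation}
The sliding-scale infrared bound of Aizenman and Duminil-Copin \cite[Theorem 5.6]{ADC} states that
\begin{equation}\label{eq:sliding}
\chi_R/R^2\le C\chi_r/r^2\qquad(1\le r\le R).
\end{equation}
The next two estimates are specific to three dimensions.

\begin{theorem}\label{thm:input}
There is $C<\infty$ such that, for all $r\ge1$:
\begin{enumerate}[(i)]
\item $\sum_{x\in\Lambda_r}G(x)^2\le Cr^3g(r)^2$;
\item $\pi(r)\le C\sqrt{g(r)}$.
\end{enumerate}
\end{theorem}

Part (i) is Huang's bubble bound \cite[Theorem 5.1]{Huang}; see also \cite[Theorem 2.11]{CLMX}. We quote it in the form labeled (UB) in \cite{LMX}. Part (ii) is deduced from it in \cite[Proposition 1.3]{LMX}. We will use (i) only through the following regularity statement.

\begin{lemma}\label{lem:regular}
For all $1\le r\le R$,
\[
cr^3g(r)\le\chi_r\le Cr^3g(r)\qquad\text{and}\qquad c\Big(\frac rR\Big)^{3/2}\le\frac{g(R)}{g(r)}\le C\,\frac rR .
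\]
\end{lemma}

\begin{proof}
By \eqref{eq:MMS}, at least $cr^3$ points of $\Lambda_r$ satisfy $G(x)\ge g(r)$. This gives the lower bound on $\chi_r$. The upper bound follows from Cauchy--Schwarz and Theorem~\ref{thm:input}(i). Inserting both bounds in \eqref{eq:sliding} gives $g(R)\le C(r/R)g(r)$. Finally,
\[
cr^3g(r)^2\le\sum_{x\in\Lambda_R}G(x)^2\le CR^3g(R)^2 .\qedhere
\]
\end{proof}

\subsection{Relaxation times and monotonicity}

The relaxation time is the least $T$ such that, for all functions $f$,
\[
\Var(f)\le T\,\cE(f),\qquad\text{where}\quad\cE(f)=\sum_{v\in V}\mu^h\big[\Var(f\mid\sigma_{V\setminus\{v\}})\big].
\]
At time $t$, the total variation distance to equilibrium is at most $2^{-\lfloor t/\tmix\rfloor}$. If it is $O(e^{-t/s})$ from every initial state, then $\trel\le s$.

The chains started from all initial states can be coupled so that their order is preserved. We write $X_t^+$ and $X_t^-$ for the chains started from all plus and all minus. The censoring inequality of Peres and Winkler \cite[Theorem 1.1]{PW} states that suppressing the updates in a deterministic space-time region makes the law of $X^+_t$ stochastically larger, and that of $X^-_t$ stochastically smaller.

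\subsection{Conventions}

Unnumbered constants $c,C\in(0,\infty)$ are absolute and may change between occurrences. Numbered constants keep their values. All radii are integers.

\section{Decoupling by a compensating field}\label{sec:decoupling}

In this section $(V,E)$ is an arbitrary finite graph, and $\mu$ is the zero-field ferromagnetic Ising model with couplings $J$. We bound the correlation between two regions of plus spins in terms of a field strong enough to cancel their effect on a separating set. The method is that of \cite[Section 4]{LMX}. We give a complete proof, since the form of the constant is important for us.

\begin{proposition}\label{prop:decouple}
Let $A,B,H\subseteq V$ be disjoint, and suppose that every path from $A$ to $B$ meets $H$. Let $h\in[0,\infty)^V$ satisfy
\begin{equation}\label{eq:compensate}
\avg{\sigma_x}^h\ge2\avg{\sigma_x\mid A\cup B=+}\qquad\text{for all }x\in H .
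\end{equation}
Then
\[
\mu(A\cup B=+)\le\exp\Big(\tfrac12\avg{(h\cdot\sigma)^2}\Big)\,\mu(A=+)\,\mu(B=+).
\]
\end{proposition}

\subsection{Deleting edges at fixed means}

For $m\in(-1,1)^V$, let
\[
\cI_J(m)=\sup_{k\in\R^V}\big\{k\cdot m-\Phi_J(k)\big\}.
\]
The function $\Phi_J$ is smooth and strictly convex, and its gradient $k\mapsto\avg{\sigma}^k_J$ is a diffeomorphism onto $(-1,1)^V$. So the supremum is attained at the unique $k$ with $\avg{\sigma}_J^k=m$.

\begin{lemma}\label{lem:delete}
Let $J'$ be obtained from $J$ by setting the coupling to zero on some edges $uv$ with $m_um_v\le0$. Then $\cI_{J'}(m)\le\cI_J(m)$.
\end{lemma}

\begin{proof}
Put $J_s=(1-s)J'+sJ$, and let $k_s$ be the maximizer in $\cI_{J_s}(m)$. By the implicit function theorem, $k_s$ is smooth in $s$. Since it is a critical point in $k$,
\[
\frac{d}{ds}\cI_{J_s}(m)=\sum_{uv\in E}(J_{uv}-J'_{uv})\Big(\avg{\sigma_u\sigma_v}_{J_s}-\avg{\sigma_u\sigma_v}^{k_s}_{J_s}\Big).
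\]
On each deleted edge, \eqref{eq:DSS2} gives
\[
\avg{\sigma_u\sigma_v}^{k_s}_{J_s}\le\avg{\sigma_u\sigma_v}_{J_s}+m_um_v\le\avg{\sigma_u\sigma_v}_{J_s}.
\]
Hence the derivative is nonnegative.
\end{proof}

\subsection{The decoupling inequality}

We apply Lemma~\ref{lem:delete} to the edges along which the compensated magnetization changes sign.

\begin{proof}[\textbf{\emph{Proof of Proposition~\ref{prop:decouple}}}]
Fix $t>0$ and put $a=t\one_A$, $b=t\one_B$ and $p=a+b$. Let $m=\avg{\sigma}^{p-h}$. For $x\in H$, inequality \eqref{eq:DSS1} with $k=-h$ gives
\[
m_x\le\avg{\sigma_x}^{-h-p}+2\avg{\sigma_x}^p\le-\avg{\sigma_x}^h+2\avg{\sigma_x\mid A\cup B=+}\le0 .
\]
Here we used monotonicity in the field, spin-flip symmetry and \eqref{eq:compensate}.

Let $P=\{x:m_x>0\}$, and let $J'$ be obtained by deleting all edges between $P$ and its complement. Since $P$ avoids $H$, no connected component of $P$ meets both $A$ and $B$. Under the couplings $J'$, the spins in $A\cap P$ are therefore independent of those in $B\cap P$. Use Lemma~\ref{lem:delete}, and then take $k=p\one_P$ in the definition of $\cI_{J'}$:
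\begin{align}
\cI_J(m)\ge\cI_{J'}(m)&\ge(p\one_P)\cdot m-\Phi_{J'}(a\one_P)-\Phi_{J'}(b\one_P)\notag\\
&\ge p\cdot m-\Phi_J(a)-\Phi_J(b).\label{eq:Ilower}
\end{align}
The last step uses $m\le0$ off $P$ and Griffiths' inequalities.

On the other hand, $\cI_J(m)=(p-h)\cdot m-\Phi_J(p-h)$ by the choice of $m$. So \eqref{eq:taylor} with $k=p-h$ yields
\[
\Phi_J(p)\le\Phi_J(p-h)+h\cdot m+\tfrac12\avg{(h\cdot\sigma)^2}=p\cdot m-\cI_J(m)+\tfrac12\avg{(h\cdot\sigma)^2}.
\]
Together with \eqref{eq:Ilower}, this shows that
\[
\Phi_J(a+b)\le\Phi_J(a)+\Phi_J(b)+\tfrac12\avg{(h\cdot\sigma)^2}.
\]
Subtract $t(|A|+|B|)$ from both sides and let $t\to\infty$.
\end{proof}

\section{Crossing probabilities at the critical point}\label{sec:crossing}

We now prove Theorem~\ref{thm:crossing}. The quantity controlled by Proposition~\ref{prop:decouple} is
\[
\Gamma(r,R)=\frac{\mu_c(\Lambda_r\cup\partial\Lambda_R=+)}{\mu_c(\Lambda_r=+)\,\mu_c(\partial\Lambda_R=+)} .
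\]
The first lemma explains why we want to bring it below $2$.

\begin{lemma}\label{lem:qGamma}
For $0\le r\le R$, we have $1+q(r,R)\le\Gamma(r,R)$.
\end{lemma}

\begin{proof}
Write $A=\Lambda_r$, $B=\partial\Lambda_R$ and $w_\pm=\mu_c(A=\pm,\ B=+)$. By the Markov property, $q(r,R)=(w_+-w_-)/(w_++w_-)$. The indicator that the spins are constant on a given set is a nonnegative combination of products of spins. Griffiths' inequalities therefore give
\[
2(w_++w_-)=\mu_c(\sigma_A\text{ and }\sigma_B\text{ are each constant})\ge4\,\mu_c(A=+)\,\mu_c(B=+).
\]
Hence $1+q(r,R)=2w_+/(w_++w_-)\le\Gamma(r,R)$.
\end{proof}

\subsection{The cost of a separating layer}

At scale $s$, the natural size of a spin average is $\sqrt{g(s)}$. The next lemma bounds $\Gamma$ in terms of the magnetization on one layer, measured in these units.

\begin{lemma}\label{lem:layer}
There are $c_1,C_1\in(0,\infty)$ with the following property. Let $1\le r\le\rho<R$, $1\le s\le\rho$ and $\eps\in(0,1]$. If
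\[
\mu_c(\sigma_x\mid\Lambda_r\cup\partial\Lambda_R=+)\le c_1\eps\sqrt{g(s)}\qquad\text{for all }x\in\partial\Lambda_\rho ,
\]
then $\Gamma(r,R)\le\exp\big(C_1\eps^2(\rho/s)^6\big)$.
\end{lemma}

\begin{proof}
Take $h=\kappa\one_{\Lambda_{3\rho}}$ with $\kappa=\eps/(|\Lambda_s|\sqrt{g(s)})$. By Lemma~\ref{lem:regular} and the monotonicity of $g$,
\begin{equation}\label{eq:cost}
\mu_c\big((h\cdot\sigma)^2\big)\le\kappa^2|\Lambda_{3\rho}|\,\chi_{6\rho}\le C\eps^2(\rho/s)^6 .
\end{equation}
Fix $x\in\partial\Lambda_\rho$ and put $W=\kappa\sum_{y\in\Lambda_s(x)}\sigma_y$. Lemma~\ref{lem:regular} also gives
\[
\mu_c(\sigma_xW)=\kappa\chi_s\ge c\,\eps\sqrt{g(s)},\qquad\mu_c(W^2)\le\kappa^2|\Lambda_s|\,\chi_{2s}\le C .
\]
Note that $\Lambda_s(x)\subseteq\Lambda_{3\rho}$. Using Griffiths' inequalities twice, and \eqref{eq:taylor} with $k=0$, we get
\[
\frac{\mu_c(\sigma_xe^{h\cdot\sigma})}{\mu_c(e^{h\cdot\sigma})}\ge\frac{\mu_c(\sigma_xe^W)}{\mu_c(e^W)}\ge\mu_c(\sigma_xW)\,e^{-\mu_c(W^2)/2}\ge3c_1\eps\sqrt{g(s)}
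\]
for a suitable $c_1>0$.

Now consider the critical model on $\Lambda_N$ with free boundary, and take $A=\Lambda_r$, $B=\partial\Lambda_R$ and $H=\partial\Lambda_\rho$. For $N>R$, the right-hand side of \eqref{eq:compensate} does not depend on $N$ and is at most $2c_1\eps\sqrt{g(s)}$. So \eqref{eq:compensate} holds for all large $N$. Apply Proposition~\ref{prop:decouple}, let $N\to\infty$, and use \eqref{eq:cost}.
\end{proof}

As a first application we obtain a bound with an unspecified constant. It can also be deduced from \cite[Propositions 1.3 and 3.1]{LMX}.

\begin{lemma}\label{lem:density}
There is $C_2<\infty$ such that, for every $r\ge1$ and every local function $F\ge0$ of the spins outside $\Lambda_{4r}$,
\[
\mu_c(F\mid\Lambda_r=+)\le C_2\,\mu_c(F).
\]
\end{lemma}

\begin{proof}
On the spins outside $\Lambda_{4r}$, the conditioned measure has density
\[
\frac{\mu_c(\Lambda_r=+\mid\sigma_{\Lambda_{4r}^c})}{\mu_c(\Lambda_r=+)}
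\]
with respect to $\mu_c$. By monotonicity in the boundary condition, this is at most $\Gamma(r,4r)$. It remains to bound $\Gamma(r,4r)$ uniformly in $r$.

For $x\in\partial\Lambda_{2r}$, the box $\Lambda_r(x)$ avoids $\Lambda_r\cup\partial\Lambda_{4r}$. By Theorem~\ref{thm:input}(ii) and Lemma~\ref{lem:regular}, for any $1\le s\le r$,
\[
\mu_c(\sigma_x\mid\Lambda_r\cup\partial\Lambda_{4r}=+)\le\pi(r)\le C\sqrt{s/r}\,\sqrt{g(s)} .
\]
Fix $\delta\in(0,1)$ with $C\sqrt\delta\le c_1$. If $r\ge1/\delta$, apply Lemma~\ref{lem:layer} with $\rho=2r$, $s=\lfloor\delta r\rfloor$ and $\eps=1$. This gives $\Gamma(r,4r)\le\exp(C_1(4/\delta)^6)$. If $r<1/\delta$, the FKG inequality gives $\Gamma(r,4r)\le1/\mu_c(\Lambda_r=+)\le2^{|\Lambda_r|}$, which is bounded.
\end{proof}

\subsection{A layer with small magnetization}

Theorem~\ref{thm:input}(ii) shows that a plus ball creates a magnetization at most of order $\sqrt{g(\rho)}$ at distance $\rho$. We need to gain a small factor at some scale. Write
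\[
u_r(x)=\mu_c(\sigma_x\mid\Lambda_r=+).
\]

\begin{lemma}\label{lem:goodlayer}
For all integers $r,k\ge1$ there is $j\in\{1,\dots,k\}$ such that, with $\rho=10^jr$,
\[
\max_{x\in\partial\Lambda_\rho}u_r(x)\le\frac{C}{\sqrt k}\sqrt{g(\rho)} .
\]
\end{lemma}

\begin{proof}
Let $\rho_j=10^jr$, and let $x_j$ maximize $u_r$ on $\partial\Lambda_{\rho_j}$. Define
\[
Q_j=\Lambda_{\rho_j/2}(x_j),\qquad Y_j=\mu_c(\sigma_{x_j}\mid\sigma_{Q_j^c}),\qquad Y=\sum_{j=1}^k\frac{Y_j}{\sqrt{g(\rho_j)}} .
\]
The variable $Y_j$ depends only on the spins adjacent to $Q_j$. These spins, and $Q_j$ itself, lie in the shell $\{y:\rho_j/2\le|y|\le2\rho_j\}$. The shells are pairwise disjoint and lie outside $\Lambda_{4r}$.

We claim that $\mu_c(Y^2)\le Ck$. For the diagonal terms, monotonicity, Theorem~\ref{thm:input}(ii) and Lemma~\ref{lem:regular} give
\[
|Y_j|\le\pi(\rho_j/2)\le C\sqrt{g(\rho_j)} .
\]
For $i<j$, the variable $Y_j$ does not depend on the spins in $Q_i$, and $x_i\notin Q_j$. Hence
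\[
\mu_c(Y_iY_j)=\mu_c(\sigma_{x_i}Y_j)=G(x_j-x_i)\le g(\rho_j/2)\le C\,10^{-(j-i)/2}\sqrt{g(\rho_i)g(\rho_j)},
\]
by \eqref{eq:MMS} and Lemma~\ref{lem:regular}. Summing over $i$ and $j$ proves the claim.

Since $\Lambda_r$ is disjoint from $Q_j$, we have $\mu_c(Y_j\mid\Lambda_r=+)=u_r(x_j)$. By Cauchy--Schwarz and Lemma~\ref{lem:density},
\[
\sum_{j=1}^k\frac{u_r(x_j)}{\sqrt{g(\rho_j)}}=\mu_c(Y\mid\Lambda_r=+)\le\sqrt{C_2\,\mu_c(Y^2)}\le C\sqrt k .
\]
The smallest of the $k$ terms on the left is at most $C/\sqrt k$.
\end{proof}

\subsection{Crossing a wired annulus}

We can now make $\Gamma$ close to one at a fixed aspect ratio.

\begin{proposition}\label{prop:third}
There is an integer $M\ge2$ such that $q(r,Mr)\le1/3$ for all $r\ge1$.
\end{proposition}

\begin{proof}
Let $k\ge1$ be an integer, put $R=10^{2k}r$, and let $\rho\le10^kr$ be given by Lemma~\ref{lem:goodlayer}. For $x\in\partial\Lambda_\rho$ we have $\Lambda_{R/2}(x)\subseteq\Lambda_R$. Theorem~\ref{thm:input}(ii) and Lemma~\ref{lem:regular} therefore give
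\[
\mu_c(\sigma_x\mid\partial\Lambda_R=+)\le\pi(R/2)\le C\,10^{-k/2}\sqrt{g(\rho)} .
\]
Combining this with Lemma~\ref{lem:goodlayer} through \eqref{eq:subadd}, we obtain
\[
\mu_c(\sigma_x\mid\Lambda_r\cup\partial\Lambda_R=+)\le\frac{C_3}{\sqrt k}\sqrt{g(\rho)}\qquad(x\in\partial\Lambda_\rho),
\]
where $C_3$ depends on neither $r$ nor $k$. Fix $k$ so large that $\eps=C_3/(c_1\sqrt k)$ satisfies $\eps\le1$ and $\exp(C_1\eps^2)\le4/3$. Lemma~\ref{lem:layer} with $s=\rho$ gives $\Gamma(r,R)\le4/3$. By Lemma~\ref{lem:qGamma}, the proposition holds with $M=10^{2k}$.
\end{proof}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:crossing}}}]
By Griffiths' inequalities, $q(r,R)$ is nondecreasing in $r$ and nonincreasing in $R$. For $r\le\rho<R$, contract the shell $\partial\Lambda_\rho$ in $\mathbb A(r,R)$. This increases the correlation and creates a cut vertex, across which the correlation factorizes. Hence
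\[
q(r,R)\le q(r,\rho)\,q(\rho+1,R).
\]
Let $r_i=(2M)^ir$. By Proposition~\ref{prop:third}, $q(r_i,R)\le\frac13q(r_{i+1},R)$ whenever $r_{i+1}\le R$. Iterating gives
\[
q(r,R)\le3^{-\lfloor\log(R/r)/\log(2M)\rfloor}\le3(r/R)^c,\qquad c=\frac{\log3}{\log(2M)} .\qedhere
\]
\end{proof}

\section{From crossing probabilities to polynomial mixing}\label{sec:mixing}

This section proves Corollary~\ref{cor:ratio} and Theorem~\ref{thm:main}. Throughout, $\mu$ denotes a $\beta_c$-admissible model with its field, which we omit from the notation. For disjoint nonempty $A,B\subseteq V$, we measure the interaction between $A$ and $B$ by
\[
\Delta_\mu(A,B)=\log\frac{\mu(A=+,B=+)\,\mu(A=-,B=-)}{\mu(A=+,B=-)\,\mu(A=-,B=+)} .
\]

\subsection{Spatial mixing in an arbitrary field}

The following lemma removes both the field and the geometry of the domain.

\begin{lemma}\label{lem:odds}
Let $0\le r\le R$, and assume $2R+2\le n$ if $V\subseteq\bbT_n$. Suppose that $A\subseteq\bigcup_{i=1}^N\Lambda_r(x_i)$ and that $B$ avoids each $\Lambda_R(x_i)$. Then
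\[
\Delta_\mu(A,B)\le4N\artanh q(r,R).
\]
\end{lemma}

\begin{proof}
For a configuration $a$ on $A$, let
\[
\lambda(a)=\log\frac{\mu(\sigma_A=a,\ B=+)}{\mu(\sigma_A=a,\ B=-)},
\]
so that $\Delta_\mu(A,B)=\lambda(+)-\lambda(-)$. Partition $A$ into at most $N$ nonempty sets $A_i\subseteq\Lambda_r(x_i)$, and switch them from minus to plus one at a time. The $i$th increment of $\lambda$ equals $\Delta_{\mu_i}(A_i,B)$, where $\mu_i$ is $\mu$ conditioned on the current values on $A\setminus A_i$. Each $\mu_i$ is $\beta_c$-admissible, so it suffices to treat $N=1$.

Condition on $\sigma_A$ and $\sigma_B$ each being constant. The result is a ferromagnetic Ising model, with a field, on the graph in which $A$ and $B$ are contracted to vertices $\mathsf a$ and $\mathsf b$. The joint law of these two spins is proportional to
\[
\exp\big(K\sigma_{\mathsf a}\sigma_{\mathsf b}+\theta\sigma_{\mathsf a}+\theta'\sigma_{\mathsf b}\big),\qquad\text{where }4K=\Delta_\mu(A,B),
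\]
for some $\theta,\theta'\in\R$. After we add the fields $-\theta$ at $\mathsf a$ and $-\theta'$ at $\mathsf b$, their covariance is exactly $\tanh K$. By \eqref{eq:DSS2}, $\tanh K$ is therefore at most the zero-field correlation $\avg{\sigma_{\mathsf a}\sigma_{\mathsf b}}$ on the contracted graph.

Finally, add the missing vertices and edges in and around $\Lambda_R(x_1)$, and raise all couplings to $\beta_c$. Merge $\Lambda_r(x_1)$ with $\mathsf a$, and merge all vertices outside $\Lambda_R(x_1)$ with $\mathsf b$. These operations produce $\mathbb A(r,R)$, and by Griffiths' inequalities they can only increase the zero-field correlation. Thus $\tanh K\le q(r,R)$.
\end{proof}

\begin{proof}[\textbf{\emph{Proof of Corollary~\ref{cor:ratio}}}]
We may assume that $A$ and $B$ are nonempty. Let $D=\dist(A,B)$, $r=\lfloor(D-1)/M\rfloor$ and $R=Mr\le D-1$. On a torus we have $D\le n/2$, so $2R+2\le n$.

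Choose a maximal family of points $x_1,\dots,x_N\in A$ at pairwise distances greater than $r$. The boxes $\Lambda_r(x_i)$ cover $A$, and each $\Lambda_R(x_i)$ avoids $B$. Since $r+1\ge D/M$ and $\diam(A)\le D/\alpha$, we have $N\le C(1+M/\alpha)^3$. Moreover, $q(r,R)\le1/3$ if $r\ge1$, and $q(0,0)=\tanh(6\beta_c)$. By Lemma~\ref{lem:odds}, $\Delta:=\Delta_\mu(A,B)$ is bounded by a constant depending only on $\alpha$.

Write $\mu(a,b)$ for the joint marginal on $A\cup B$. By the FKG lattice condition, the function
\[
\ell(a,b)=\log\frac{\mu(a,b)\,\mu(-,-)}{\mu(a,-)\,\mu(-,b)}
\]
is nondecreasing in $a$ and in $b$. Hence $0\le\ell\le\Delta$. Since
\[
\mu(b\mid a)=\frac{\mu(-,b)\,e^{\ell(a,b)}}{\sum_{b'}\mu(-,b')\,e^{\ell(a,b')}},
\]
we obtain $e^{-2\Delta}\le\mu(b\mid a)/\mu(b\mid a')\le e^{2\Delta}$ for all $a,a',b$. Averaging over $a'$ gives the corollary.
\end{proof}

\subsection{A two-block inequality}

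The lower bound in Corollary~\ref{cor:ratio} gives a Poincar\'e inequality for the dynamics that resamples the complement of $A$ or the complement of $B$. The argument is standard; compare \cite{Martinelli,LS}.

\begin{lemma}\label{lem:twoblock}
Let $A,B\subseteq V$ be disjoint with $\dist(A,B)\ge\frac13\diam(A)$. Let $T$ be the largest relaxation time among the models obtained by conditioning $\mu$ on $\sigma_A$, or by conditioning it on $\sigma_B$. Then $\trel\le2K_{1/3}\,T$.
\end{lemma}

\begin{proof}
Put $\gamma=1/K_{1/3}$. By Corollary~\ref{cor:ratio}, the law of $(\sigma_A,\sigma_B)$ is a mixture of the product of its marginals, with weight $\gamma$, and of another law with the same marginals. So for centered functions $F$ of $\sigma_A$ and $F'$ of $\sigma_B$,
\[
\mu(FF')\le(1-\gamma)\|F\|_2\|F'\|_2 .
\]
Given a centered function $f$, take $F=\mu(f\mid\sigma_A)$ and $F'=\mu(f\mid\sigma_B)$, and put $S=\|F\|_2^2+\|F'\|_2^2$. Then
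\[
S=\mu\big(f(F+F')\big)\le\|f\|_2\sqrt{(2-\gamma)S},
\]
so $S\le(2-\gamma)\|f\|_2^2$. Therefore
\[
\gamma\Var(f)\le2\|f\|_2^2-S=\mu\big[\Var(f\mid\sigma_A)\big]+\mu\big[\Var(f\mid\sigma_B)\big]\le2T\,\cE(f).\qedhere
\]
\end{proof}

\subsection{The recursion over scales}

It remains to iterate Lemma~\ref{lem:twoblock}, and to pass from the relaxation time to the mixing time without any dependence on the field.

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:main}}}]
Let $\nu$ be the product measure with the same field as $\mu$ and zero couplings. There are at most $3|V|$ edges, so
\begin{equation}\label{eq:product}
e^{-6\beta_c|V|}\le\mu(\sigma)/\nu(\sigma)\le e^{6\beta_c|V|} .
\end{equation}

\emph{Boxes.} Let $T(n)$ be the supremum of $\trel$ over all $\beta_c$-admissible models with $V\subseteq\{1,\dots,n\}^3$. A product measure has relaxation time $1$. Comparing variances and Dirichlet forms through \eqref{eq:product} shows that $T(2)<\infty$.

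For $n\ge3$, put $m=\lfloor n/3\rfloor\ge n/5$. For a coordinate direction $i$, take
\[
A=V\cap\{x_i\le m\},\qquad B=V\cap\{x_i>n-m\}.
\]
These sets are at distance more than $n/3$, so Lemma~\ref{lem:twoblock} applies. (If one of them is empty, no cut is needed in this direction.) The conditioned models are $\beta_c$-admissible and have width at most $n-m$ in direction $i$. Cutting in the three directions in turn gives
\[
T(n)\le(2K_{1/3})^3\,T(\lfloor4n/5\rfloor).
\]
Hence $T(n)\le Cn^{z_0}$ for an absolute constant $z_0$.

\emph{Tori.} For $V\subseteq\bbT_n$, use instead $A=V\cap\{x_i=0\}$ and $B=V\cap\{x_i=\lfloor n/2\rfloor\}$. After cutting in all three directions, each remaining vertex set avoids a coordinate plane in every direction. Its graph is then isomorphic to a subgraph of $\{1,\dots,n-1\}^3$. Thus $\trel\le(2K_{1/3})^3\,T(n-1)$.

\emph{Mixing time.} With probability at least $7/8$, every clock rings before time $t_0=\log(8|V|)$. Condition on a realization of the clocks for which this happens. Whatever the neighboring spins, an update at $v$ produces the value $\sigma_v$ with probability at most $e^{12\beta_c}\nu(\sigma_v)$. Considering the last update at each vertex and using \eqref{eq:product}, we see that the conditional law of $X_{t_0}$ has density at most $e^{18\beta_c|V|}$ with respect to $\mu$. By $L^2$ contraction, the total variation distance at time $t_0+t$ is at most
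\[
\tfrac18+e^{9\beta_c|V|-t/\trel} .
\]
Therefore $\tmix\le t_0+C|V|\,\trel$, and the theorem holds with $z=z_0+3$.
\end{proof}

\section{Relaxation near and at the critical point}\label{sec:slowing}

We conclude with Theorem~\ref{thm:slowing}. Both parts compare the dynamics with the dynamics in a box of suitable radius, and balance the influence of the boundary against the time the box needs to equilibrate. This is a familiar scheme for monotone systems \cite{MO,MS,GS}. We follow Mossel and Sly \cite{MS} for part (i).

\subsection{Decay of the boundary influence}

Theorem~\ref{thm:input}(ii) and Lemma~\ref{lem:regular} give
\begin{equation}\label{eq:onearm}
\pi(r)\le C(r+1)^{-1/2}\qquad(r\ge0).
\end{equation}
Above the critical temperature we need faster decay, starting at a scale polynomial in $(\beta_c-\beta)^{-1}$.

\begin{lemma}\label{lem:subcritical}
For $0<\beta<\beta_c$ and $n\ge1$, we have $\pi_\beta(2n)\le\exp\big(-c(\beta_c-\beta)\sqrt n\big)$.
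\end{lemma}

\begin{proof}
Let $\theta_n(\beta)$ be the probability that, in the wired FK--Ising model on the $\ell^1$-ball of radius $2n$, the origin is connected to $\ell^1$-distance $n$. Put $\theta_0=1$. Duminil-Copin, Raoufi and Tassion \cite[proof of Theorem 1.2]{DRT} show that, for $0<\beta\le\beta_c$,
\[
\theta_n'(\beta)\ge c\,\frac{n}{\sum_{k<n}\theta_k(\beta)}\,\theta_n(\beta).
\]
Comparison of boundary conditions and monotonicity in $\beta$ give
\[
\pi_\beta(2n)\le\theta_n(\beta)\le\pi(\lfloor n/4\rfloor).
\]
By \eqref{eq:onearm}, the denominator above is at most $C\sqrt n$. Thus $(\log\theta_n)'\ge c\sqrt n$, and we integrate from $\beta$ to $\beta_c$.
\end{proof}

\subsection{Reduction to a finite box}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:slowing}}}]
(i) Take $r=2\lceil L(\beta_c-\beta)^{-3}\rceil$, where $L$ is a large absolute constant. By Lemma~\ref{lem:subcritical}, $\pi_\beta(r)\le\exp(-cr^{1/6})$. So we may fix $L$ such that $|\Lambda_{r+1}|\,\pi_\beta(r)\le1/4$ for every $\beta$. By Theorem~\ref{thm:main}, there is a time $s\le Cr^{z+1}$ at which every $\beta_c$-admissible dynamics in a box of radius $r$ is within total variation distance $1/(8|\Lambda_{r+1}|)$ of equilibrium. Tori of side at most $2r+1$ are covered directly by Theorem~\ref{thm:main}, so we assume that any torus has side at least $2r+2$.

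Under the monotone coupling, let
\[
\delta(t)=\max_{x\in V}\bbP\big(X_t^+(x)\ne X_t^-(x)\big).
\]
Fix $x$ and $t$, and put $Q=V\cap\Lambda_r(x)$. Let $\widetilde X^\pm$ be the chains obtained by suppressing all updates outside $Q$ during $(t,t+s]$. By the censoring inequality,
\begin{equation}\label{eq:censor}
\bbP\big(X^+_{t+s}(x)\ne X^-_{t+s}(x)\big)\le\bbP\big(\widetilde X^+_{t+s}(x)=1\big)-\bbP\big(\widetilde X^-_{t+s}(x)=1\big).
\end{equation}
Condition on the two configurations at time $t$. If they agree on $V\cap\Lambda_{r+1}(x)$, they contribute nothing to the right-hand side of \eqref{eq:censor}.

Otherwise, compare each censored chain with its equilibrium measure on $Q$. These two measures have fields $k+p$ and $k-p$, where $p\ge0$ is at most the field that plus spins outside $Q$ would induce. By \eqref{eq:DSS1} and Griffiths' inequalities, the probabilities they give to $\{\sigma_x=1\}$ differ by at most $\pi_\beta(r)$. A union bound over $\Lambda_{r+1}(x)$ now gives
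\[
\delta(t+s)\le|\Lambda_{r+1}|\,\delta(t)\Big(\pi_\beta(r)+\frac{2}{8|\Lambda_{r+1}|}\Big)\le\frac{\delta(t)}2 .
\]
The total variation distance to equilibrium at time $t$ is therefore at most $|V|\,2^{-\lfloor t/s\rfloor}$. This yields $\trel\le s/\log2$ and $\tmix\le Cs\log(2|V|)$, which is the claim with $z'=3(z+1)$. The bound on $\Z^3$ follows by applying the Poincar\'e inequality in $\Lambda_n$ to a local function and letting $n\to\infty$.

(ii) The lower bound follows from monotonicity and spin-flip symmetry. For the upper bound, $X_t^+$ is dominated by the chain in $\Lambda_r$ with plus boundary condition, started from all plus. By Theorem~\ref{thm:main} and \eqref{eq:onearm},
\[
\bbE[X_t^+(0)]\le\pi(r)+2\cdot2^{-\lfloor t/(Cr^z)\rfloor}\le Cr^{-1/2}+Ce^{-ct/r^z} .
\]
Taking $r=\lfloor t^{1/(2z)}\rfloor$ gives $\bbE[X_t^+(0)]\le Ct^{-1/(4z)}$.
\end{proof}

\end{document}
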